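\documentclass[11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\newtheorem*{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\FF}{\mathbf F}
\newcommand{\I}{\mathbb I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\f}{{\boldsymbol f}}
\newcommand{\g}{{\boldsymbol g}}
\newcommand{\bE}{\mathbf E}
\newcommand{\bh}{\mathbf h}
\newcommand{\pp}{\mathfrak p}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fl}{\mathfrak l}
\newcommand{\one}{\mathbf 1}
\newcommand{\Nm}{\mathrm N}
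\newcommand{\rH}{\mathrm H}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\qi}{\mathsf i}
\newcommand{\qj}{\mathsf j}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\len}{length}

\begin{document}

\title[The three-variable main conjecture for $\GL_2$]{The three-variable Iwasawa main conjecture for $\GL_2$ and theta series modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the three-variable Iwasawa--Greenberg main conjecture, integrally, for every residually irreducible and $p$-distinguished Hida family, over any imaginary quadratic field of discriminant prime to the level in which $p>3$ splits. There is no condition on the tame level, the tame character, the root number or the size of the Galois image. The lower bound for the Selmer group is proved for all twists by ray class characters of conductor prime to $p$. The new ingredient is a nonvanishing theorem for Fourier coefficients of Klingen Eisenstein series on $\mathrm U(2,2)$ which needs no self-duality.
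\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $p>3$ be a prime and $\cO$ the integer ring of a finite extension of $\Q_p$. Consider a Hida family $\f\in\I[[q]]$ of tame level $N$ and arbitrary tame character, with $\I$ a normal domain finite over $\cO[[T]]$. Let $K$ be an imaginary quadratic field whose discriminant $-D_K$ is prime to $N$ and in which $p=\pp\bar\pp$ splits. Write $\Gamma_K$ for the Galois group of the $\Z_p^2$-extension $K_\infty/K$, and $R=\I[[\Gamma_K]]$. We make one hypothesis on $\f$:
\begin{equation}\label{MT}
\text{the residual representation $\bar\rho_\f$ is irreducible and $p$-distinguished.}\tag{MT}
\end{equation}
The Galois representation $T_\f$, normalized to have an unramified quotient at $p$, is then free of rank two over $\I$.

Let $X(\f/K)$ be the dual of the Greenberg Selmer group of $\mathrm{Hom}(T_\f,\mu_{p^\infty})$ over $K_\infty$. Let $L_p(\f/K)\in R$ be Hida's three-variable Rankin--Selberg $p$-adic $L$-function, multiplied by a congruence number of $\f$. These are denoted $X_{\tt Gr}(\mathcal K_\infty,A_\f)$ and $L_p^{\tt Hi}(\f/\mathcal K)$ by Castella--Wan \cite{CW}.

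\begin{conj}[{\bf Iwasawa--Greenberg}]
The $R$-module $X(\f/K)$ is torsion, and $L_p(\f/K)$ generates its characteristic ideal.
\end{conj}

Earlier results concern trivial tame character, and depend on the part $N^-$ of $N$ that is inert in $K$. Skinner--Urban \cite{SU} treat the case where $N^-$ is a squarefree product of an odd number of primes, at all of which $\bar\rho_\f$ ramifies. Castella--Wan \cite[Thm.~A]{CW} treat a positive even number of such primes, for $N$ squarefree and $\I$ regular, after inverting $p$. For elliptic curves satisfying the Heegner hypothesis, the two-variable conjecture is proved in \cite{BCS,YZ} under conditions on the Galois image. We remove all of these restrictions.

\begin{ThmA}
Assume \eqref{MT}. Then $X(\f/K)$ is $R$-torsion, and
\[
\Char_R(X(\f/K))=(L_p(\f/K))
\]
as ideals in $R$. The same holds for the twist by any power $\omega^i$ of the Teichm\"uller character.
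\end{ThmA}

The upper bound for the Selmer group will come from Kato's Euler system \cite{Kato}. Its large image hypothesis was recently removed by Xu \cite{Xu2}, following work of Fan--Wan; in \cite{Xu1,Xu2} this leads to the cyclotomic main conjecture for forms of trivial nebentypus, under a mild residual condition. Our contribution is the lower bound, which we prove more generally. Let $\xi$ be a finite order character of $G_K$ whose conductor $\mathfrak f$ is prime to $p$. The twisted objects $X(\f/K,\xi\omega^i)$ and $L_p(\f/K,\xi\omega^i)$ are defined in \S\S\ref{sec:L}--\ref{sec:Iw}. By convention, a non-torsion module has characteristic ideal zero.

\begin{ThmB}
Assume \eqref{MT}. For every $\xi$ and $i$ as above,
\[
\Char_R(X(\f/K,\xi\omega^i))\subset(L_p(\f/K,\xi\omega^i)).
\]
\end{ThmB}

With the Beilinson--Flach Euler system \cite{KLZ} in place of Kato's, this gives the main conjecture for twists that do not come from $\Q$.

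\begin{ThmC}
In addition to \eqref{MT}, assume that:
\begin{itemize}
\item $p\geq7$ and the image of $\bar\rho_\f$ contains $\SL_2(\FF_p)$,
\item $\mathfrak f$ is prime to $pND_K$,
\item $\xi(\pp)$ and $\xi(\bar\pp)$ are distinct in the residue field.
\end{itemize}
Then $X(\f/K,\xi\omega^i)$ is $R$-torsion and the inclusion in Theorem~B is an equality.
\end{ThmC}

\begin{rem}
For other characters $\xi$ we do not prove the opposite inclusion. By Proposition~\ref{prop:crit} it would suffice to do so on a single cyclotomic line.
\end{rem}

\begin{rem}
Lower bounds with general twists $\xi$ were obtained in \cite{Wan,CLW} for the $p$-adic $L$-function in which the CM form is dominant. They assume trivial nebentypus and local conditions, and in general they omit certain height one primes.
\end{rem}

We now describe the proof of Theorem~B. The framework is that of \cite{SU}: a family of Klingen Eisenstein series on $\mathrm U(2,2)$ has the $p$-adic $L$-function in its constant terms, and one must show that the family is nonzero modulo each height one prime $P$ of $R$. As Skinner and Urban found, its Fourier coefficients are built from products of a Rankin--Selberg value for $\f\times g$ and a toric period of $g$, with $g$ on a definite quaternion algebra. The hard primes are those coming from $\I[[\Gamma_K^{\rm cyc}]]$. They are handled in \cite{SU,YZ} by the vanishing of an anticyclotomic $\mu$-invariant, which requires self-duality.

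Instead of choosing one eigenform $g$, we regard the Rankin--Selberg value as a Hecke operator $t$ on all modular forms modulo $p$. The Cartier operator shows that $t\neq0$, even with prescribed local types. The reductions of modular curves at $p$ and at an auxiliary prime show that $t$ is still nonzero on quaternionic forms modulo $p$; this is a form of the integral basis problem, for which compare \cite{Em}. Ratner's theorem, used as by Vatsal \cite{Va} and Cornut--Vatsal \cite{CV}, then shows that $t$ does not kill the toric periods. For the remaining primes $P$ we exhibit a toric period that is a unit. There we choose the level so deep that one double coset survives, in the spirit of the stable averages of \cite{MR}. The Eisenstein series used here have more general local data than those of \cite{SU}, so we also give the congruence argument in full.

\section{$p$-adic $L$-functions}\label{sec:L}

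\subsection{Conventions}
A hat denotes finite ad\`eles, and $\Nm$ a norm or reduced norm. Galois characters are viewed as id\`ele class characters, with uniformizers corresponding to geometric Frobenius elements. We write $\varepsilon$ for the cyclotomic character, $\epsilon_K$ for the quadratic character of $K$, and $\psi$ for the standard additive character.

Let $\Sigma$ be a finite set of primes, not containing $p$ and containing the divisors of $2ND_K\Nm\mathfrak f$. Subscripts and superscripts denote components at and away from a set of primes. A \emph{modulus} is a positive integer whose set of prime divisors is $\Sigma$, and ``large'' means sufficiently divisible. Haar measures give volume one to the maximal compact subgroups outside $\Sigma$ and to some open pro-$\ell$ subgroup at each $\ell\in\Sigma$. Our $R$-valued integrals are therefore finite sums with $p$-integral weights.

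The theorems are unaffected when $R$ is replaced by a normal domain finite over it, so we enlarge $\cO$ without comment. We assume that $\FF=\cO/\varpi$ is the residue field of $R$. Since $K$ ramifies at a prime where $\bar\rho_\f$ does not, $\bar\rho_\f|_{G_K}$ is absolutely irreducible.

Write $R=R^+\hat\otimes\Lambda^-$, where $R^+=\I[[\Gamma_K^{\rm cyc}]]$ has maximal ideal $\mathfrak m^+$ and $\Lambda^-=\cO[[\Gamma_K^{\rm ac}]]$. Let $\kappa:G_\Q\to (R^+)^\times$ be $\omega^i$ times the tautological character, and let $\Psi^-:G_K\to(\Lambda^-)^\times$ be $\xi$ times the tautological character. With $T_\f^*$ the linear dual of $T_\f$, put
\[
\Psi=\Psi^-\cdot(\kappa\circ\Nm),\qquad \rho=T_\f^*(1)\otimes\Psi^{-1},\qquad \delta=\det(T_\f^*(1))\cdot\Psi^{-1}|_{\hat\Q^\times}.
\]
Thus $\rho$ is a representation of $G_K$ over $R$, $\delta$ is an odd $R^+$-valued character of $G_\Q$, and $\rho^c\simeq\rho^*\otimes\delta$. For $v\mid p$ let $\rho_v^+\subset\rho$ be the ordinary line, on which inertia acts by $\varepsilon\Psi^{-1}$, and let $\rho_v^-$ be the quotient. As characters of $G_{\Q_p}$,
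\begin{equation}\label{eq:pm}
\rho_v^+\rho_{\bar v}^-=\delta.
\end{equation}

A point $x:R\to\overline\Q_p$ is \emph{classical} if $\f_x$ has weight $k\geq8$, $\Psi_x$ has finite order, and $\delta_x\varepsilon^{k-3}$ is unramified at $p$. Classical points are Zariski dense. An \emph{$R$-adic form} is an element of the completed tensor product of $R$ with the space of $p$-adic modular forms. A $q$-expansion over $R$ is such a form if its classical specializations are modular of a fixed tame level.

\subsection{Modular forms}
Forms on $\GL_2$ are ad\`elic, for the automorphy factor $(cz+d)^k$. They have level $\GL_2(\Z_\ell)$ for $\ell\notin\Sigma\cup\{p\}$, level $U_1(p^\infty)$ at $p$, and arbitrary level at $\Sigma$. A cusp form $G$ is determined by its Kirillov function $a(y,G)$, $y\in\hat\Q^\times$; its $q$-expansion on the component of $\diag(u,1)$ is $\sum_{n>0}a(nu,G)q^n$. The central character of $\f$ is $\det(T_\f^*)\varepsilon^{-1}$.

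Let $n(y)$ be the positive rational number, prime to $\Sigma p$, that generates the ideal of $y^{\Sigma p}$. Given a modulus $M$ and a sequence $(a_n)$ indexed by the positive integers prime to $\Sigma p$, we denote by $[a_n]_M$ the function
\[
y\mapsto\kappa(y^p)\,a_{n(y)}\,\one_{\Z_p^\times}(y_p)\,\one_{1+M\Z_\Sigma}(y_\Sigma),
\]
and also the form with this Kirillov function, if there is one. Here $a_n=0$ for non-integral $n$. For instance, $\g=[\sum_{\Nm\mathfrak a=n}\Psi^-(\mathfrak a)]_M$ is the depleted CM family of $\Psi$.

An odd character $\delta'$ and a section of the corresponding induced representation of $\GL_2(\Q_\Sigma)$ give an ordinary Eisenstein family. Its Kirillov function is
\[
y\mapsto\one_{\Z_p}(y_p)\,\sigma_{\delta'}(n(y))\,e(y_\Sigma),\qquad \sigma_{\delta'}(n)=\sum_{d\mid n}\delta'(d).
\]
The sections supported on the big cell give $e=\delta'\cdot s$, with $s$ an arbitrary Schwartz function on $\Q_\Sigma$. \emph{The letter $E$ always denotes such a big cell family with $\delta'=\delta$.}

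\subsection{Congruence modules}
By \eqref{MT} the local Hecke algebra of $\f$ is Gorenstein \cite[p.~482]{Wi}. Hence the congruence ideal of $\f$ has a generator $c_\f$, and $c_\f$ times the coefficient of $\f$ is a surjective $\I$-valued functional on the ordinary $\I$-adic cusp forms with the level and character of $\f$. Let $\lambda_0$ be its composite with the ordinary projector and with integration over the image of $U_1(N)_\Sigma$ in $\mathrm{PGL}_2(\Q_\Sigma)$. It is defined on all $R$-adic cusp forms with the central character of $\f$.

\emph{The letter $\lambda$ always denotes an $\cO$-linear combination of $\GL_2(\Q_\Sigma)$-translates of $\lambda_0$}, and $\bar\lambda$ its reduction modulo the maximal ideal. Each $\lambda$ is an eigenvector for the Hecke operators outside $\Sigma$, including $U_p$, with the eigenvalues of $\f$.

\begin{lem}\label{lem:ihara}
We have $\bar\lambda_0\neq0$. If $\bar\lambda$ is invariant under $\SL_2(\Q_\ell)$ for some $\ell\in\Sigma$, then $\bar\lambda=0$.
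\end{lem}

\begin{proof}
The ordinary locus is affine and $p>3$. So the trace maps between prime-to-$p$ levels are surjective on $p$-adic forms, and so is the twisted trace over the center that projects to a given central character. This proves the first claim, and lets us view $\bar\lambda$ as a functional on all ordinary cusp forms modulo $\varpi$. By the $\Lambda$-adic Eichler--Shimura isomorphism \cite{Oh}, these forms are a quotient of the ordinary \'etale cohomology modulo $\varpi$, functorially in the tame level. By Poincar\'e duality, $\bar\lambda$ becomes a class in the mod $\varpi$ cohomology of the tower of modular curves, with the eigenvalues of $\bar\rho_\f$ up to twist. Ihara's lemma \cite{Ri} says that an $\SL_2(\Q_\ell)$-invariant class is Eisenstein.
\end{proof}

\subsection{Rankin--Selberg $p$-adic $L$-functions}
Let $M\mid M'$ be large moduli. Let $E'$ be the Eisenstein family of $\delta\epsilon_K\varepsilon^{-1}$ whose section at $\Sigma$ is supported on the product of the Borel subgroup with $\sm10{M'\Z_\Sigma}1$, and equals $1$ on the latter group. Set
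\begin{equation}\label{eq:LSigma}
\cL^\Sigma=\lambda_0(\g\cdot E')\in R.
\end{equation}
This is Hida's construction of the $\Sigma$-imprimitive $p$-adic $L$-function (\cite{Hi1}, \cite[\S12]{SU}). If $\f_x$ has weight $k\geq2$ and $\Psi_x$ has finite order, then
\begin{equation}\label{eq:interp}
x(\cL^\Sigma)=x(uc_\f)\,\mathcal E_p(x)\,\frac{\Gamma(k-1)^2\,L^{\Sigma p}(\rho_x^*(1),0)}{(2\pi)^{2k-2}\langle\f_x,\f_x\rangle}.
\end{equation}
Here $u\in R^\times$, and $\mathcal E_p(x)$ is the usual factor at $p$, which is nonzero when $\Psi_x$ is sufficiently ramified at $\pp$ and $\bar\pp$. The $L$-value is that of the conjugate form of $\f_x$ over $K$, twisted by $\Psi_x$, at $s=k-1$.

Let $P_v\in R$ be the Euler polynomial of $\rho^*(1)$ at a place $v$ of $K$ above $\Sigma$, and put
\[
L_p(\f/K,\xi\omega^i)=\cL^\Sigma\prod\nolimits_{v}P_v^{-1}.
\]
Up to a unit, this is independent of $\Sigma$. Suppose $\mathfrak f$ is prime to $N$. The $\epsilon$-factors away from $p$ interpolate to units, so the functional equation identifies this element, up to a unit, with $c_\f$ times Hida's function interpolating $L(\f_x/K,\Psi_x^{-1},1)$. For $\xi\omega^i=1$ it is $L_p(\f/K)$.

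\section{Iwasawa theory}\label{sec:Iw}

\subsection{Selmer groups}
Let $W=\rho\otimes_RR^\vee$ and $W_v^-=\rho_v^-\otimes_RR^\vee$, where $\vee$ denotes the Pontryagin dual. Let $X^\Sigma$ be the dual of
\[
\ker\Bigl\{\rH^1(G_{K,\Sigma p},W)\to\prod\nolimits_{v\mid p}\rH^1(K_v,W_v^-)\Bigr\},
\]
and let $X=X(\f/K,\xi\omega^i)$ be the dual of the subgroup of classes unramified at $\Sigma$. For $\xi\omega^i=1$ this is $X(\f/K)$, by Shapiro's lemma.

The decomposition group of $v\mid p$ is open in $\Gamma_K$. Hence the largest quotient of $R$ over which $\rho_v^-$ is trivial is finite over $\I$, and
\begin{equation}\label{eq:codim}
\text{$\rho_v^-$ is nontrivial modulo every height one prime of $R$.}
\end{equation}

A \emph{cyclotomic line} is the specialization $R\to\cO[[\Gamma_K^{\rm cyc}]]$ attached to a point $\phi$ of $\I$ for which $\f_\phi$ comes from a newform of level $N$ and weight at least $4$. Such points exist. We write $X_\phi^\Sigma$ and $X_\phi$ for the dual Selmer groups of the specialized representation.

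\begin{lem}\label{lem:sel}
\textup{(1)} There is $D\in R$ with $\Char_R(X^\Sigma)=(D)$, whose image on each cyclotomic line generates the characteristic ideal of $X^\Sigma_\phi$.

\textup{(2)} $\Char_R(X^\Sigma)=\Char_R(X)\prod_v(P_v)$, and likewise on each cyclotomic line.
\end{lem}

\begin{proof}
Let $C$ be the fiber of $\mathrm R\Gamma(G_{K,\Sigma p},\rho)\to\bigoplus_{v\mid p}\mathrm R\Gamma(K_v,\rho_v^-)$. It is a perfect complex of Euler characteristic zero, compatible with base change. Since $\bar\rho_\f|_{G_K}$ is irreducible, global duality shows that $C\otimes^{\mathbf L}\FF$ has cohomology only in degrees $1$ and $2$. So $C\simeq[R^n\to R^n]$; let $D$ be the determinant. The group $\rH^1(C\otimes R^\vee)$ is an extension of $(X^\Sigma)^\vee$ by $\bigoplus_v\rH^0(K_v,W_v^-)$. The dual of the latter is pseudo-null by \eqref{eq:codim}. Its analogue on a cyclotomic line is finite, because the $U_p$-eigenvalue of $\f_\phi$ is not a root of unity. This proves (1).

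The local term $(\rH^1(K_v,W)/\rH^1_{\rm ur})^\vee$ has characteristic ideal $(P_v)$, as in \cite[\S2]{GV}. If $X$ is torsion, the compact Selmer group of $\rho^*(1)$ has rank zero and is torsion-free, so it vanishes. By Poitou--Tate duality the kernel of $X^\Sigma\to X$ is then the sum of the local terms. If $X$ is not torsion, both sides of (2) are zero.
\end{proof}

\subsection{The abelian main conjecture}
Let $\zeta^\Sigma\in R$ be the imprimitive Kubota--Leopoldt function of $\delta$. At a classical point of weight $k$ its value is
\[
(1-\delta_x(p))\,\Gamma(k-2)(-2\pi\sqrt{-1})^{2-k}L^\Sigma(\delta_x^{-1}\varepsilon,0),
\]
where $\delta_x(p)$ is the crystalline Frobenius eigenvalue. It is integral because any Euler factor in $\Sigma$ cancels the possible pole. Let $Y^\Sigma$ be the dual of the group of classes in $\rH^1(G_{\Q,\Sigma p},\delta\otimes R^\vee)$ that vanish at $p$. The theorems of Mazur--Wiles \cite{MW} and Ferrero--Washington, with class field theory at the primes in $\Sigma$, give
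\begin{equation}\label{eq:MW}
\len_{R_P}Y_P^\Sigma=\ord_P\zeta^\Sigma\qquad\text{for every height one prime $P\subset R$.}
\end{equation}

\section{Theta series}\label{sec:theta}

\subsection{The nonvanishing theorem}
Fix a prime $\ell_0\equiv-1\pmod{8D_K}$ not dividing $pN\Nm\mathfrak f$, and assume $\ell_0\in\Sigma$. It is inert in $K$. The quaternion algebra $B=K\oplus\qj K$ with $\qj^2=-\ell_0$ ramifies exactly at $\ell_0$ and $\infty$. Let $\cO_B\supset\cO_K\oplus\qj\cO_K$ be a maximal order, and $B^1$ the group of norm one elements. For $\ell\neq\ell_0$ identify $B_\ell$ with $\mathrm M_2(\Q_\ell)$, in such a way that $K_\ell$ is diagonal when $\ell$ splits.

For $\ell\in\Sigma$, let $\mathcal H_\ell$ consist of the upper and lower unipotent subgroups of $B_\ell^\times$ if $\ell$ splits in $K$, and of the single group $B^1_\ell$ otherwise. Consider $R$-valued functions $\varphi=\varphi_\Sigma\,\varphi_p\,\one_{\hat\cO_B^{\Sigma p}}$ on $\hat B$ such that:
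\begin{itemize}
\item $\varphi_\Sigma$ is a Schwartz function, and $\int_H\varphi_\Sigma(xh)\,dh=0$ for all $x\in B_\Sigma^\times$, $\ell\in\Sigma$, $H\in\mathcal H_\ell$;
\item $\varphi_p$ is continuous and supported on $\cO_{B,p}^\times$, and $\varphi_p(xu)=\Psi(u)^{-1}\varphi_p(x)$ for $u\in\cO_{K,p}^\times$.
\end{itemize}
Define $\theta_\varphi$ by
\begin{equation}\label{eq:theta}
a(y,\theta_\varphi)=\sum_{x\in B^\times/K^\times}\int_{a\in\hat K^\times,\ \Nm(xa)=y}\Psi(a)\varphi(xa)\,da,
\end{equation}
where we use the Haar measure on the norm one id\`eles. Modulo any open ideal of $R$ this is a combination of theta series of the norm form of $B$. So $\theta_\varphi$ is an $R$-adic cusp form. Its central character is $\Psi\varepsilon^{-2}$, so that $\theta_\varphi E$ has the central character of $\f$. Let
\[
\fc=\bigl(\lambda(\theta_\varphi E)\;:\;\text{all }\varphi,\ \lambda,\ E\bigr)\subset R.
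\]

\begin{thm}\label{thm:NV}
If $\Sigma$ is large enough, no height one prime of $R$ contains $\fc$.
\end{thm}

A height one prime $P$ either meets $R^+$ trivially, or is extended from $R^+$ and so lies in $\mathfrak m^+R$. The first case is treated in \S\ref{ss:A} and the second in \S\S\ref{ss:cartier}--\ref{ss:CM}.

We first express $\theta_\varphi$ through Hecke operators. Let $A$ be a quotient of $\Lambda^-$. Let $\cA(A)$ be the module of continuous functions $F:B^\times\backslash\hat B^\times/(\hat\cO_B^{\Sigma p})^\times\to A$, smooth at $\Sigma$, with $F(gz)=\Psi^-(z)^{-1}F(g)$ for $z\in\hat\Q^\times\cO_{K,p}^\times$. For $n$ prime to $\Sigma p$ put $T_nF(g)=\sum_hF(gh^{-1})$, where $h$ runs over the elements of $\hat\cO_B^{\Sigma p}$ whose norm generates $(n)$, modulo units on the left. Put
\[
\nu(F)=\int_{\hat K^\times/K^\times\hat\Q^\times}\Psi^-(a)F(a)\,da .
\]
Call $F$ \emph{typical} if, for each $\ell\in\Sigma$, some open pro-$\ell$ subgroup $J_\ell\subset B_\ell^\times$ acts on $F$ by a character that is nontrivial on $J_\ell\cap H$ for all $H\in\mathcal H_\ell$.

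\begin{lem}\label{lem:dict}
Let $F\in\cA(A)$ be typical and $M$ a modulus. Then $\theta_F=[\nu(T_nF)]_M$ is a form over $R^+\hat\otimes A$, and every $\lambda(\theta_FE)$ lies in the image of $\fc$.
\end{lem}

\begin{proof}
By strong approximation, $\hat B^\times=B^\times B_\Sigma^\times(\hat\cO_B^\Sigma)^\times$. A partition of unity at a small level therefore gives a compactly supported function $\varphi^0$ on $B_\Sigma^\times(\hat\cO_B^\Sigma)^\times$, with the same behavior as $F$ under $\cO_{K,p}^\times(\hat\cO_B^{\Sigma p})^\times$, such that
\[
F(g)=\sum_{x\in B^\times/\Q^\times}\int_{\hat\Q^\times}\xi(z)\varphi^0(xgz)\,dz.
\]
After projecting to the characters of the groups $J_\ell$, the integrals of $\varphi^0$ over all $H\in\mathcal H_\ell$ vanish.

Note that $\lambda((d\theta)E)=(\lambda\circ d)(\theta\cdot d^{-1}E)$ for $d=\diag(y_0,1)$ with $y_0\in\Q_\Sigma^\times$, and that $d^{-1}E$ is again a big cell family. So we are free to translate Kirillov functions at $\Sigma$. In particular we may take $M$ large. By linearity we may then assume that $\varphi^0$ is supported where $\Nm(g_\Sigma)\in y_0(1+M\Z_\Sigma)$; cutting by the norm preserves the vanishing of the integrals.

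Let $\varphi$ agree with $\varphi^0\cdot\kappa_p(\Nm\,\cdot)^{-1}$ at $\Sigma p$. It lifts to a sum of $R$-valued functions of the allowed shape. In \eqref{eq:theta} the factors involving $\kappa$ combine to $\kappa(y^p)$, and the rest is invariant under $y\mapsto yu$ for $u\in(1+M\Z_\Sigma)(\hat\Z^\Sigma)^\times$. Averaging over $u$ turns the integral into one over $\hat K^\times$. Thus, for $y_\Sigma\in y_0(1+M\Z_\Sigma)$ and $y_p\in\Z_p^\times$, and with $c$ a unit volume,
\[
a(y,\theta_\varphi)=c\,\kappa(y^p)\sum_{x\in B^\times/K^\times}\int_{\hat K^\times}\Psi^-(a)\,(T_{n(y)}\varphi^0)(xa)\,da=c\,\kappa(y^p)\,\nu(T_{n(y)}F).
\]
For other $y$ the coefficient vanishes. So $\theta_F$ is a unit times a translate of $\theta_\varphi$.
\end{proof}

\subsection{A unit toric period}\label{ss:A}

\begin{prop}\label{prop:unit}
If $\Sigma$ is large enough, there is a typical $F\in\cA(\Lambda^-)$ such that $\nu(F)$ is a unit and the $T_n$ act on $F$ through the Hecke algebra of a finite-dimensional space of weight two cusp forms.
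\end{prop}

\begin{proof}
Let $\qi=\sqrt{-D_K}\in K$, let $\qi'$ be a $B^\times$-conjugate of $\qi$, and put $K'=\Q(\qi')$. Let $x_\pm$ be the fixed points of $K_p'^\times$ for the right action on $\mathbf P^1(\Q_p)$. By weak approximation we can arrange that $x_\pm$ are not fixed by $K_p^\times$, and that $x_-=x_+a_0$ with $a_0\in K_p^\times$ and $\ord_p\Nm a_0$ odd. Of the two unramified square roots $\chi$ of $\xi^{-1}|_{\Q_p^\times}$, choose one with
\begin{equation}\label{eq:chi}
\xi(a_0)\chi(\Nm a_0)\not\equiv1\pmod\varpi.
\end{equation}
Choose a finite order Hecke character $\xi'$ of $K'\simeq K$ that equals $\xi^{-1}$ on $\hat\Q^\times$ and $\chi\circ\Nm$ on $K_p'^\times$. One can take $\xi^{-1}\xi_1/\xi_1^c$ for a character $\xi_1$ with suitable components at $p$. Enlarge $\Sigma$ so that, outside $\Sigma p$, the character $\xi'$ is unramified, $\qi'$ is integral, and the component of $\qi'$ in $\qj K$ is a unit.

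Let $\qj'\neq0$ be a pure quaternion orthogonal to $\qi$ and $\qi'$. For a large modulus $M$, the formula $\tau(u)=\psi(\tr(\qj'u)/M^3)$ defines a character of $J=1+M^2\cO_{B,\Sigma}$. It is trivial on $J\cap K'_\Sigma$ and nontrivial on each $J\cap H$. Given a locally constant function $h$ on $\mathbf P^1(\Q_p)$, define $f=f_pf^p$ on $\hat B^\times$ as follows. The function $f^p$ is supported on $(\hat K'^p)^\times J(\hat\cO_B^{\Sigma p})^\times$, where it equals $\xi'\cdot\tau$, and
\[
f_p(g)=\chi(\Nm g)\bigl(h(x_+g)-h(x_-g)\bigr).
\]
Then $f$ has compact support modulo $\hat K'^\times$, and we set $F_h(g)=\sum_{x\in K'^\times\backslash B^\times}f(xg)$.

The map $h\mapsto F_h$ is a homomorphism from a twist of the Steinberg representation of $B_p^\times$. It is determined by the image of an Iwahori-fixed vector, so the $T_n$ act on it as required. It extends to continuous $h$. Let $F=F_h$, where $h$ is supported on $x_+\cO_{K,p}^\times$ and $h(x_+u)=\Psi^-(u)^{-1}$. Then $F\in\cA(\Lambda^-)$ is typical. Modulo the maximal ideal, $h$ is a characteristic function and
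\[
\nu(F)\equiv\sum_{x\in K'^\times\backslash B^\times}\int_{\hat K^\times/K^\times\hat\Q^\times}\xi(a)f(xa)\,da.
\]

Suppose $x$ contributes. The rational number $\tr(\qi'x\qi x^{-1})$ has absolute value at most $2D_K$, and its denominator outside $\Sigma$ is bounded independently of $M$. It is $\Sigma$-adically close to $\tr(\qi'\qi)$, so for large $M$ the two are equal. Then $x\qi x^{-1}$ and $\qi$ differ by a rotation about $\qi'$, that is, $x\in K'^\times K^\times$. Hence
\[
\nu(F)\equiv\prod\nolimits_\ell\int_{K_\ell^\times/\Q_\ell^\times}\xi(a)f_\ell(a)\,da.
\]

For $\ell\notin\Sigma\cup\{p\}$, an element $a$ in the support has $a^{-1}\qi'a$ integral. This forces $\bar a/a$ to be a unit, so the factor is $1$. At $p$ the factor is $1-\xi(a_0)^{-1}\chi(\Nm a_0)^{-1}$, a unit by \eqref{eq:chi}.

For $\ell\in\Sigma$, write $a=tu$ with $t\in K_\ell'^\times$ and $u\in J_\ell$. The map $a\mapsto a^{-1}\qi'a$ is a closed embedding of $K_\ell^\times/\Q_\ell^\times$. So after scaling, $a-1$ and $t-1$ are divisible by $M^2$ up to a bounded factor. Such elements normalize $J_\ell$, and hence the support is an open pro-$\ell$ subgroup. On it $\xi(a)=\xi'(t)=1$, and $\tau(u)=1$ because $\tr(\qj'u)=\tr(\qj'(t^{-1}-1)(a-1))$ is divisible by $M^3$. So this factor is a unit as well.
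\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:NV} when $P\cap R^+=0$]
Let $F$ be as in Proposition~\ref{prop:unit}. Applying Hecke operators, write $p^cF$ as a sum of typical eigenvectors. Since $p\notin P$, one of them, say $F'$, has $\nu(F')\notin P$. Its eigenvalues are those of a weight two newform $g$, so $\theta_{F'}=\nu(F')[a_n(g)]_M$. By Lemma~\ref{lem:dict}, it is enough to find $\lambda$ and $E$ for which $\lambda([a_n(g)]_ME)\in R^+$ is nonzero.

Specialize at a classical point with $\kappa_x$ highly ramified, and unfold as in \cite{Hi1}. We get a nonzero factor at $p$ and $\infty$, an absolutely convergent Euler product (the Rankin product at $s=k-1$), and local integrals at $\Sigma$. The latter pair the section of $E$ with the function
\[
\gamma\mapsto\int_{\Q_\Sigma^\times}W_g(\diag(y,1)\gamma)\,W_\lambda(\diag(y,1)\gamma)\,d^\times y.
\]
Here $W_g$ and $W_\lambda$ are the Whittaker functions of $[a_n(g)]_M$ and of the cusp form that represents $\lambda$. Since $W_\lambda$ can be any vector in its Whittaker model, up to a scalar, we can make this function nonzero at $\gamma=1$. It is locally constant and the big cell is dense, so some big cell section pairs nontrivially with it.
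\end{proof}

\subsection{The Cartier operator}\label{ss:cartier}
We now reduce modulo $\mathfrak m^+$. Let $M$ be a modulus with $M_{\ell_0}=\ell_0$ that is large at the other primes. Put $Q_{\ell_0}=\ell_0^3$, and $Q_\ell=M_\ell^4$ at the other primes of $\Sigma$; at split primes we also allow $Q_\ell=\ell M_\ell^4$. With $Q=\prod Q_\ell$, define
\[
J=\left\{\sm abcd:\ a,d\in1+M\Z_\Sigma,\ b\in M^{-1}\Z_\Sigma,\ c\in QM^{-1}\Z_\Sigma\right\},
\]
and its characters $\tau^+=\psi(b)$, $\tau^-=\psi(c/Q)$ and $\tau=\tau^+\tau^-$. The element $w_Q=\sm01Q0$ normalizes $J$ and exchanges $\tau^+$ and $\tau^-$. If $\bar\delta$ is quadratic and different from $\epsilon_K$, we assume that $\Sigma$ contains a prime $\ell_1$ split in $K$ with $\bar\delta(\ell_1)=-1$.

\begin{prop}\label{prop:cartier}
For suitable $M$, $Q$, $\lambda$ and $E$, there is a $p$-adic cusp form $g$ over $\FF$, of type $(J,\tau)$ and central character $\xi\varepsilon^{-2}$, with $\bar\lambda([a_n(g)]_ME)\neq0$.
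\end{prop}

Here $a_n(g)$ is the value of the Kirillov function at the id\`ele $n^{\Sigma p}$.

\begin{proof}
A matrix computation shows the following. If a vector is fixed by the integral matrices congruent to $\sm1*01$ modulo $M_\ell$, then its $\psi(yb)$-component under $\sm1{M^{-1}\Z_\ell}01$ has type $(\tau^+)^y$ under $J_\ell$.

Apply this to the Eisenstein family that is spherical at $\ell_0$ and has $e_\ell=\one_{\Z_\ell^\times}$ at the other primes of $\Sigma$. It shows that the family $E$ with $e=\one_{-1+M\Z_\Sigma}$ has type $(\tau^+)^{-1}$.

Next apply it to $\bar\lambda_0$, one prime at a time. By Lemma~\ref{lem:ihara}, some diagonal translate is fixed by $\sm1{\Z_\ell}01$ but not by $\sm1{\ell^{-1}\Z_\ell}01$. At $\ell_0$ no translation is needed, as $\bar\lambda_0$ is spherical there. So a component with $y$ a unit is nonzero, and a further diagonal translation makes $y=1$. Composing with $w_Q$, we get $\bar\lambda\neq0$ with $\bar\lambda(uG)=\tau^-(u)\bar\lambda(G)$ for $u\in J$. As in Lemma~\ref{lem:ihara}, we extend $\bar\lambda$ to forms without central character by the trace over the center.

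The components of our modular curve are indexed by $u\in(\Z/M)^\times$. We claim that, for a suitable $Q$, there is a component on which both $\bar\lambda$ and the $p$-depletion $E^{[p]}$ are nonzero. The $q$-expansion of $E^{[p]}$ is $\sum\sigma_{\bar\delta}(n)q^n$, summed over $p\nmid n$ with $nu\equiv-1\pmod M$. Take $n$ to be a product of distinct primes $\ell$ with $\bar\delta(\ell)\neq-1$. This shows that $E^{[p]}$ is nonzero on every component, unless $\bar\delta$ is quadratic and unramified at $p$. In that case it is nonzero on one coset of $\ker\bar\delta$. If $\bar\delta\neq\epsilon_K$, changing $Q_{\ell_1}$ translates the support of $\bar\lambda$ by $\ell_1$, so one of the two choices works. If $\bar\delta=\epsilon_K$, then $\bar\lambda$ is nonzero on both cosets. Indeed, they are exchanged by $T_\ell$ for inert $\ell$, and some such $T_\ell$ has nonzero eigenvalue because $\bar\rho_\f|_{G_K}$ is absolutely irreducible.

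On such a component, $G\mapsto G\,dq/q$ identifies the cusp forms with the regular differentials $\Omega$ on the affine curve obtained by removing the supersingular points from the Igusa curve of level $p$. A power of $U_p$ acts as a power of the Cartier operator $\mathcal C$. In a local parameter, $\mathcal C^r$ maps $z^m\overline\FF_p[[z]]dz$ onto $\overline\FF_p[[z]]dz$ as soon as $p^r>m$. Hence $\mathcal C^r(E^{[p]}\Omega)=\Omega$ for large $r$. Since $\bar\lambda$ is a $U_p$-eigenvector with nonzero eigenvalue, $\bar\lambda(GE^{[p]})\neq0$ for some $G$.

Projecting, we may assume that $G$ has type $\tau$ and central character $\Psi\varepsilon^{-2}$. We have $U_p(GE^{[p]})=U_p(G^{[p]}E)$, so $\bar\lambda(G^{[p]}E)\neq0$. The type forces the Kirillov function of $G$ to be supported on $1+M\Z_\Sigma$ and invariant under this group. So $G^{[p]}=[a_n(g)]_M$, where $g$ is the twist of $G^{[p]}$ by $\bar\kappa^{-1}$.
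\end{proof}

\subsection{Transfer to the quaternion algebra}
Let $\fl$ be the maximal ideal of $\cO_{B,\ell_0}$. Say that a function on $B^\times\backslash\hat B^\times$ has \emph{level exactly $\fl^2$} if it is fixed by $1+\fl^2$ and its average over $1+\fl$ is zero. Let $\cA_m$ be the finite-dimensional space of $\FF$-valued functions of level exactly $\fl^2$ which have central character $\xi^{-1}$, type $(J_\ell,\tau)$ at $\ell\in\Sigma\smallsetminus\{\ell_0\}$, principal level $p^m$ at $p$, and maximal level elsewhere.

\begin{prop}\label{prop:JL}
Let $g$ be as in Proposition~\ref{prop:cartier}. If $m$ is large, then every finite sum $t=\sum c_nT_n$ over $\FF$ with $\sum c_na_n(g)\neq0$ acts nontrivially on $\cA_m$.
\end{prop}

\begin{proof}
We first remove the $p$-part of the center. At level $Mp^m$ the center acts through a finite group $\Delta\times\Delta'$, where $\Delta$ is the Sylow $p$-subgroup. Let $s(n)\in\Delta$ be the square root of the $\Delta$-component of $n^{\Sigma p}$. Lift the $c_n$ to $\cO$ and put $t'=e\sum c_nT_ns(n)$, where $e$ is the idempotent of $\xi^{-1}|_{\Delta'}$. The operator $t'$ commutes with multiplication by functions of the $\Delta$-component of the reduced norm. So if we drop the central character from the definition of $\cA_m$, the $e$-part of the resulting space is a sum of copies of $\cA_m$, on each of which $t'$ acts as $t$. It suffices to show that $t'$ is nonzero on this larger space.

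Let $Z$ be the compact modular curve of level $\ker\tau\cdot U_1(p^m)$, and $e_\tau$ the idempotent of $(J,\tau)$. We let $T_n$ and the center act on $Z$ compatibly with the Jacquet--Langlands correspondence, so that $a_1(T_nG)=a_n(G)$. As $\Delta$ fixes $g$, we have $e_\tau t'g\neq0$.

\emph{Reduction modulo $p$.} On the Igusa curve of level $p^m$, the differential $dq/q$ vanishes to order $p^{2m-1}$ at each supersingular point, and the ramification index over level $p$ is $p^{m-1}$ \cite[Ch.~12]{KM}. So $g\,dq/q$ is holomorphic there when $m$ is large. This Igusa curve is a union of components of the reduced special fiber of a regular model $\mathcal Z$ of $Z$ over $\Z_p[\mu_{p^m}]$ \cite[Ch.~13]{KM}. Extended by zero, $g\,dq/q$ is a section of the dualizing sheaf of the special fiber. Such sections are the reductions of N\'eron differentials on the Jacobian, since $\mathrm{Pic}^0(\mathcal Z)$ is the identity component of its N\'eron model. If $e_\tau t'$ killed $\rH^1(Z_{\overline\Q},\FF)$, it would be divisible by $\varpi$ in $\mathrm{End}(\mathrm{Jac}\,Z)\otimes\cO$, and would therefore kill $g$. So $t'$ is nonzero on $e_\tau\rH^1(Z_{\overline\Q},\FF)$.

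\emph{Reduction modulo $\ell_0$.} Up to conjugation, $J_{\ell_0}$ is the pro-$\ell_0$ Iwahori subgroup and $\tau$ is an affine generic character of it. Pass to a covering of full level at $\ell_0$. Its special fiber is a union of Igusa curves crossing at the supersingular points. On each of them the unipotent radical of a Borel subgroup of $\GL_2(\Z_{\ell_0})$ acts trivially, and the vanishing cycles are supported at the supersingular points (\cite[\S13.7]{KM}; see \cite{Ca}). The character $\tau$ is nontrivial on the intersection of $J_{\ell_0}$ with each of these unipotent radicals. So $e_\tau$ kills the cohomology of the special fiber, and
\[
e_\tau\rH^1(Z_{\overline\Q},\cO)\simeq e_\tau\bigoplus_{x\text{ supersingular}}(\mathrm R^1\Psi\,\cO)_x ,
\]
where $\mathrm R^1\Psi$ denotes nearby cycles. By Serre--Tate theory the right side is, Hecke-equivariantly, a module of $\cO_{B,\ell_0}^\times$-equivariant functions on $B^\times\backslash\hat B^\times$ with values in a free $\cO$-module. Taking coordinates embeds it, with torsion-free cokernel, in a sum of copies of the $\cO$-valued functions.

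An irreducible representation of $\GL_2(\Q_{\ell_0})$ in characteristic zero that contains $\tau$ is a supercuspidal of conductor $\ell_0^3$. Its Jacquet--Langlands transfer is trivial on $1+\fl^2$ and has no $(1+\fl)$-invariants. By strong multiplicity one, the coordinate functions have level exactly $\fl^2$. Reducing modulo $\varpi$ completes the proof. (The types $\tau$ and $\tau^{-1}$ are conjugate, so passing to contragredients is harmless.)
\end{proof}

\subsection{CM points}\label{ss:CM}

\begin{prop}\label{prop:CM}
Suppose $t$ acts nontrivially on $\cA_m$. Then there are a finite quotient $A$ of $\Lambda^-/\varpi$ and a typical $F\in\cA(A)$ with $\nu(tF)\neq0$, such that $F$ is an $A$-linear combination of $B_{\Sigma p}^\times$-translates of elements of $\cA_m$.
\end{prop}

\begin{proof}
Choose an eigenvector $F_1\in\cA_m$ for $1+\fl$ with $tF_1\neq0$. For $\ell\in\Sigma$ let $C_\ell$ be the maximal compact subgroup of $K_\ell^\times/\Q_\ell^\times$. Let $\Pi_\ell=\int_{C_\ell}\xi(z)z\,dz$, acting by right translation, and put $\Pi=\prod\Pi_\ell$ and $C=\prod C_\ell$. We first arrange that $\Pi tF_1\neq0$. We translate $F_1$ only at non-split primes, so that it stays typical.

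If $\ell$ splits, then $\diag(u,1)$ moves $\tau$ to a different character of $J_\ell$ unless $u\equiv1\pmod M$. So $\Pi_\ell$ is injective on vectors of type $\tau$. Likewise $\FF_{\ell_0^2}^\times/\FF_{\ell_0}^\times$ permutes the nontrivial characters of $(1+\fl)/(1+\fl^2)$ freely. So $\Pi_{\ell_0}$ is injective on each of their eigenspaces.

Let $\ell\neq\ell_0$ be non-split, and let $\pi$ be an irreducible quotient of the representation of $B_\ell^\times$ over $\overline\FF_p$ generated by $tF_1$. A conjugate of $(J_\ell,\tau)$ is the character $\psi((b+c)/M^2)$ of the principal congruence subgroup of level $M$. Conjugating by $\sm111{-1}$, we see that $\pi$ contains the character $\psi((a-d)/M^2)$ at level $2M$. Hence a twist of $\pi$ contains a split fundamental stratum. The argument of \cite[\S14.2]{BH}, which involves only pro-$\ell$ groups, shows that the Jacquet module of $\pi$ contains a pair of characters with ramified ratio. So $\pi$ is a full principal series \cite{Vi}. As $C_\ell$ acts simply transitively on $\mathbf P^1(\Q_\ell)$, the operator $\Pi_\ell$ is nonzero on $\pi$, and so on some translate of $tF_1$.

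Translation by a uniformizer of $B_{\ell_0}$ changes the sign of $\epsilon_K\circ\Nm$, and $\Pi$ preserves it. So we may assume that $F_2=\Pi tF_1$ is nonzero at a point where $\epsilon_K\circ\Nm=1$, hence on $z\hat B^1$ for some $z\in\hat K^\times$. It is not constant on $z\hat B^1$, because it has level exactly $\fl^2$. By strong approximation, $b\mapsto F_2(zb)$ is not constant on $B_p^1$.

Let $\cG=\hat K^\times/K^\times\hat\Q^\times(\hat\cO_K^{\Sigma p})^\times$, and let $\cG_0$ be the kernel of $\cG\to\Gamma_K^{\rm ac}$. The group $C$ embeds in $\cG_0$ with finite index; let $a_1=1,\dots,a_s$ represent the cosets. We claim that $(a_j/a_{j'})_p\notin K^\times\Q_p^\times$ for $j\neq j'$. Otherwise $a_j/a_{j'}$ is represented by an id\`ele $a$ with $a_p=1$. A power of $a$ is the product of some $x\in K^\times$, a rational id\`ele, and a unit away from $p$. Looking at $p$ gives $x\in\Q$. So $a$ is compact modulo $\hat\Q^\times$, and its class lies in $C$, a contradiction.

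The functions $b\mapsto F_2(za_jb)$ are invariant under cocompact lattices $\Gamma_j\subset B_p^1$, which are conjugates by $(za_j)_p$ of $p$-arithmetic subgroups of $B^1$. These subgroups have commensurator $B^\times\Q_p^\times$, so by the claim the $\Gamma_j$ are pairwise non-commensurable. By Ratner's theorem, the diagonal image of $B_p^1$ in $\prod_j\Gamma_j\backslash B_p^1$ is then dense (\cite[\S4]{Va}, \cite{CV}). Therefore $\sum_j\xi(a_j)F_2(za_jb)\neq0$ for some $b$. After translating $F_1$ by $b$, we have
\begin{equation}\label{eq:coset}
\int_{z\cG_0}\xi(a)\,tF_1(a)\,da\neq0 .
\end{equation}

Let $U\subset\cO_{K,p}^\times/\Z_p^\times$ be an open pro-$p$ subgroup fixing $F_1$. Take $A=\FF[\Gamma_K^{\rm ac}/U]$ and $F=\sum_u\Psi^-(u)\,uF_1$, summed over $u\in\cO_{K,p}^\times/\Z_p^\times U$. The coefficient of $z$ in $\nu(tF)\in A$ is \eqref{eq:coset}.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:NV}]
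Take $M,\lambda,E,g$ from Proposition~\ref{prop:cartier} and $m$ from Proposition~\ref{prop:JL}. Let $\mathbb T$ be the span of the $T_n$ in $\mathrm{End}(\cA_m)$. Consider the space spanned by $[a_n(g)]_M$ and by those $[u(T_n)]_M$, for $u\in\mathrm{Hom}(\mathbb T,\FF)$, that are forms of central character $\Psi\varepsilon^{-2}$. It has finite dimension. So there is a finite sum $t=\sum c_nT_n$ such that
\[
\bar\lambda([a_n]_ME)=\sum c_na_n
\]
on this space. In particular $\sum c_na_n(g)\neq0$, so $t$ acts nontrivially on $\cA_m$.

Let $F$ be given by Proposition~\ref{prop:CM}. The $T_n$ act on $F$ through $\mathbb T$, so the $\FF$-coordinates of $\theta_F$ modulo $\mathfrak m^+$ lie in our space. Hence
\[
\lambda(\theta_FE)\equiv\sum c_n\nu(T_nF)=\nu(tF)\neq0\quad\text{in }A.
\]
By Lemma~\ref{lem:dict}, $\fc\not\subset\mathfrak m^+R$.
\end{proof}

\section{Eisenstein series}\label{sec:Eis}

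\subsection{Siegel Eisenstein families}
Let $G_n=\mathrm U(n,n)$, with Siegel Levi elements $m(h)=\diag(h,h^{*-1})$. Let $\eta$ be a character of $\hat K^\times/K^\times$, unramified outside $\Sigma$ and $\bar\pp$, with $\eta|_{\hat\Q^\times}=\delta^{-1}\varepsilon^3$. For a large modulus $M$, the image of $\hat\Q^\times$ in the ray class group modulo $M\bar\pp^\infty$ has finite index, and $\delta^{-1}\varepsilon^3$ factors through it. So $\eta$ exists after a finite extension of $R$, which we make. At a classical point of weight $k$, it comes from a character of $\hat K^\times$ that is unramified at $p$ and equals $a\mapsto\bar a^{-k}$ on $K^\times$. Put $\delta_n=\eta^{-1}\varepsilon^n\epsilon_K^{n-1}$ on $\hat\Q^\times$, so that $\delta_3=\delta$ and $\delta_2=\delta\epsilon_K\varepsilon^{-1}$.

For a form of scalar weight $k$, we write $a(T,m(h)g)$ for $(\det h_{\bar\pp})^k$ times its $T$-th Fourier coefficient at $m(h)g$, where $h\in\GL_n(\hat K)$ and $g\in G_n(\hat\Q^p)$. Then $a(T,m(\gamma h)g)=a(\gamma^*T\gamma,m(h)g)$ for $\gamma\in\GL_n(K)$. We write
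\[
T=\sm\beta v{v^*}t,\qquad t'=t-v^*\beta^{-1}v,
\]
where $\beta$ has size $n-1$. A \emph{section} is a smooth function $\Phi:G_n(\Q_\Sigma)\to R$ that transforms by $\eta(\det h)$ under the Siegel parabolic.

\begin{prop}\label{prop:siegel}
For $n\leq3$ and each section $\Phi$ there is an $R$-adic form $E_n(\Phi)$ on $G_n$. Its classical specializations are Siegel Eisenstein series, whose data outside $\Sigma$ are independent of $\Phi$ and spherical away from $p$. Moreover:
\begin{enumerate}
\item For $T>0$ we have $a(T,m(h))=\eta(\det h)\prod_\ell A_\ell(h_\ell^*Th_\ell)$, where $A_p$ is the characteristic function of the integral matrices. For $\ell\in\Sigma$, $A_\ell(T)$ is $\delta_n(\det T)$ times the $T$-th Whittaker integral of $\Phi$. For other $\ell$ and $\beta$ unimodular, $A_\ell(T)=\one(v\text{ integral})\sum_{j=0}^{\ord_\ell t'}\delta_n(\ell)^j$.
\item For all $T\geq0$, the coefficient $a(T,m(h_p)g)$ depends on $h_p$ only through the factor $\eta(\det h_p)A_p(h_p^*Th_p)$.
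\item The Siegel operator takes $E_3(\Phi)$ to a unit times $\zeta^\Sigma E_2(\Phi|_{G_2})$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a classical point. Take the spherical section outside $\Sigma$, and multiply the Eisenstein series by $z_1\cdots z_n$, where
\[
z_j=\Gamma(k-j+1)(-2\pi\sqrt{-1})^{j-k-1}L^\Sigma(\delta_j^{-1}\varepsilon,0).
\]
Up to a unit independent of the point, Shimura's formulas \cite[\S\S13, 18]{Sh} give the product in (1), with
\[
A_\ell(T)=\delta_n(\det T)F_{\ell,T}(\eta(\ell))\qquad(\ell\notin\Sigma).
\]
Here $F_{\ell,T}\in\Z[X]$ is the Siegel polynomial. For integral $T$ with $\beta$ unimodular it equals $\sum_{j\leq\ord_\ell t'}(\epsilon_K(\ell)^{n-1}\ell^nX)^j$. The Whittaker integrals at $\Sigma$ stabilize on a compact set depending only on $T$ and the level \cite{Kar}, so they interpolate to elements of $R$.

At $p$, the functional equation of the Siegel polynomial \cite[\S2]{Ik} gives $A_p(T)=F_{p,T}(Y)$, where $Y=p^{-2n}\eta(p)^{-1}$ is divisible by $p$. Applying the $r$-th power of the Siegel $U_p$-operator, suitably normalized, replaces this by $\one(T\text{ integral})F_{p,p^rT}(Y)$. As $r\to\infty$, the Siegel series of $p^rT$ tends coefficientwise to that of the zero matrix. So $F_{p,p^rT}(Y)$ tends $p$-adically to the unit $\prod_{j\leq n}(1-\delta_j(p))^{-1}$. The limit is taken in the finite-dimensional space of sections of Siegel parahoric level at $p$, so it is again an Eisenstein series. Dividing it by this unit gives (1).

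The normalizing factor is now $\prod_j(1-\delta_j(p))z_j$. Each term is interpolated by an imprimitive Kubota--Leopoldt function in $R$, and the third is $\zeta^\Sigma$. The Siegel operator commutes with $U_p$, and takes an unnormalized Eisenstein series to that of the restricted section. This gives (3). By induction on $n$ and $\GL_n(K)$-equivariance, it also gives (2) and the interpolation of the singular coefficients.
\end{proof}

\subsection{Klingen Eisenstein families}
Let $n\in\{2,3\}$. For $v\in K_p^{n-1}$, put $\varphi^\circ(v)=\Psi(v_1)^{-1}$ if $v$ is integral and $v_1$ is a unit, and $\varphi^\circ(v)=0$ otherwise. Twist $E_n(\Phi)$ by replacing $A_p(T)$ with $A_p(T)\varphi^\circ(v)$. At a classical point the result is a finite combination of unipotent translates at $p$, so it is still an Eisenstein series. Restrict it to $G_{n-1}\times G_1$.

Define $\mu$ by $\eta(a)\mu(\bar a)=\Psi(a)$; on $\hat\Q^\times$ it is the central character of $\f$. To a form $G$ on $G_1$ attach the form on $\GL_2$ given by
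\[
G^\natural(g)=\int_{K^1\backslash\{a\,:\,\Nm a=\det g\}}\mu(\bar a)\,G(g\bar a^{-1})\,da
\]
when $\det g$ is a norm, and extended by $\GL_2(\Q)$-invariance and by zero. Applying $G\mapsto\lambda(G^\natural)$ in the second variable, we get an $R$-adic form $\bE_n(\Phi,\lambda)$ on $G_{n-1}$.

Call $\Phi$ \emph{good} if, at each $\ell\in\Sigma$, it is supported on the open orbit of $G_{n-1}\times G_1$ in the variety of Lagrangians. In the big cell, with coordinates $\sm*u{u^*}*$, this orbit is the locus where $u$ is nonzero at every place above $\ell$.

\begin{prop}\label{prop:klingen}
Let $\Phi$ be good and $\bE=\bE_3(\Phi,\lambda)$.
\begin{enumerate}
\item $\bE$ is an ordinary eigenform. At the split primes outside $\Sigma p$, its eigenvalues are those of the Galois representation $\eta\varepsilon^{-3}\otimes(1\oplus\delta\oplus\rho^c)$.
\item The singular Fourier coefficients of $\bE$ at all ordinary cusps are divisible by $\zeta^\Sigma\cL^\Sigma$.
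\item As $\Phi$ and $\lambda$ vary, the Fourier coefficients of $\bE$ generate an ideal containing $\fc$.
\end{enumerate}
\end{prop}

\begin{proof}
The coefficient $a(\beta,m(b))$ of $\bE_n$ is $\lambda(G^\natural)$, where the $t$-th coefficient of $G$ at $m(a)$ is a sum over $v\in K^{n-1}$. By Proposition~\ref{prop:siegel}(2), each term depends on $b_p$ and $a_p$ only through
\begin{equation}\label{eq:pfactor}
\eta(a_p\det b_p)\,\one(b_p^*\beta b_p\text{ integral})\,\varphi^\circ(b_p^*va_p)\,\one_{\Z_p}(t\Nm a_p).
\end{equation}

(1) Suppose that $b_p^*\beta b_p$ is integral, and multiply $b_p$ by an integral scalar in $K_p^\times$. By \eqref{eq:pfactor}, this applies a power of $U_p$ to $G^\natural$, up to a unit. So it multiplies $a(\beta,m(b))$ by a unit that depends only on the scalar. For integral $d\in K_p^\times$ we also have
\[
\sum\nolimits_{x\in\cO_{K,p}/d}\varphi^\circ\bigl(v_1,d^{-1}(v_2+xv_1)\bigr)=\varphi^\circ(v_1,v_2).
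\]
Hida's operators at $p$ send $a(\beta,m(b))$ to $\sum_{x\bmod t_1/t_2}a\bigl(\beta,m(b\sm1x01\diag(t_1,t_2))\bigr)$, with $t_2$ and $t_1/t_2$ integral. These two facts show that they act on $\bE$ by units.

At a classical point $x$, the functional $G\mapsto\lambda(G^\natural)$ is integration against a cusp form in the dual of the representation attached to $(\f_x,\mu_x)$. By the pullback formula (\cite[\S22]{Sh}, \cite[\S11]{SU}), $\bE_x$ is a Klingen Eisenstein series. The $\GL_1$-part of its inducing datum is $\eta$, which contributes $\eta\varepsilon^{-3}$ and $\eta^{-c}=\eta\varepsilon^{-3}\delta$. The $G_1$-part is attached to $(\f_x,\mu'_x)$, where $\eta(a)\mu'(\bar a)=\Psi(\bar a)$; this is because exchanging the factors of $G_1\times G_1\subset G_2$ conjugates $v$. It contributes $T_{\f_x}^*\otimes(\mu')^{-c}\varepsilon^{-2}=\eta\varepsilon^{-3}\rho^c$.

(3) Identify $B$ with $K^2$ as a right $K$-space, so that its norm form is $\beta_0=\diag(1,\ell_0)$. Let $\varphi$ and $E$ be given. For $\beta$ in a small neighborhood $\Omega$ of $\beta_0$ at $\Sigma$, choose $b_\beta$ continuously with $b_\beta^*\beta b_\beta=\beta_0$ and $b_{\beta_0}=1$. Put
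\[
A_\Sigma(T)=\one_\Omega(\beta)\,\varphi_\Sigma(x)\,e(t-\Nm x),\qquad x=b_\beta^{-1}\beta^{-1}v .
\]
Then $A_\Sigma(T)/\delta(\det T)$ is a Schwartz function. Its inverse Fourier transform defines a section $\Phi$ supported on the big cell.

This section is good. Indeed, suppose that $u$ vanishes at a place above $\ell$. Then $x\mapsto\psi(\tr_{K/\Q}u^*v)$ is constant on $B_\ell$ if $\ell$ is non-split, and depends on one column of $x$ if $\ell$ splits. In both cases it is right invariant under some $H\in\mathcal H_\ell$, and so is $\Nm x$. Hence the integral over $v$ vanishes.

As $\Phi$ is supported on the big cell, only $T>0$ contribute at the points $m(h)$. Suppose that $\varphi_p(x)=\varphi^\circ(\gamma x)$ for some $\gamma\in\GL_2(K_p)$. By Proposition~\ref{prop:siegel}(1), the coefficient $a(\beta_0,m(b_p))$, with $b_p^*\beta_0=p^r\gamma$ and $r$ large, is a unit times $\lambda(U_p^{2r}G^\natural)$. Here $G$ is the form whose $t$-th coefficient at $m(a)$ is
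\[
\eta(a)\sum_{\Nm x+t'=t}\varphi(xa)\,a(t'\Nm a,E).
\]
Comparing with \eqref{eq:theta} gives $G^\natural=\theta_\varphi E$. So this coefficient is a unit times $\lambda(\theta_\varphi E)$.

Finally, $\cO_{B,p}^\times/\cO_{K,p}^\times$ is open in $\mathbf P^1(K_p)$. The functions $\varphi^\circ(\gamma x)$ with $\gamma\in\diag(1,p^{-r})\GL_2(\cO_{K,p})$ are unit-valued on the preimages of arbitrarily small balls, and zero elsewhere. So they span a dense submodule of the allowed $\varphi_p$. Ideals of $R$ are closed, and (3) follows.

(2) Translation by $G_2(\Q_\Sigma)$ preserves good sections. So it suffices to treat $a(\beta,m(b))$ with $\beta=\diag(\beta_1,0)$ and $b_p\in\GL_2(\cO_{K,p})$. Then $v=(v_1,0)$, and $\varphi^\circ(b_p^*v)$ is an $R$-multiple of $\varphi^\circ(v_1)$. By Proposition~\ref{prop:siegel}(3), our coefficient is an $R$-multiple of $\zeta^\Sigma$ times a coefficient of $\bE_2(\Phi',\lambda)$. Here $\Phi'$ is the restriction to $G_2$ of a translate of $\Phi$. It is good, because in both cases the open orbit consists of the Lagrangians that meet the space of the last factor $G_1$ trivially. We must show that $\cL^\Sigma$ divides all coefficients of $\bE_2(\Phi',\lambda)$.

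At a classical point, $\bE_2(\Phi',\lambda)$ is a doubling integral, and so it factors over the places. The open orbit is a copy of $G_1(\Q_\Sigma)$, on which $\Phi'$ has compact support. So the integral at $\Sigma$ is a finite $R$-linear combination of translations. Thus $\bE_2(\Phi',\lambda)_x$ is the restriction to $G_1$ of a pure tensor in the representation attached to $(\f_x,\mu_x')$, with the following components. Outside $\Sigma p$ it is the normalized spherical vector. At $p$ it is a vector $v_x$ independent of $\Phi'$ and $\lambda$. At $\Sigma$ it is an $R$-linear combination of $\GL_2(\Q_\Sigma)$-translates of the Atkin--Lehner conjugate of $\f$, normalized to have first coefficient $1$. These translates have Kirillov functions in $R$, by the $q$-expansion principle.

By the first step of (1), we may assume that $b_p^*\beta_1b_p=1$. Hence there are numbers $c_x$, namely the values at $1$ of the Kirillov functions of the $v_x$, with the following property: every coefficient of every $\bE_2(\Phi',\lambda)$ specializes to $x(r)c_x$ for some $r\in R$.

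To find $c_x$ we compute one coefficient. Let $\Phi'$ be the big cell section given by the characteristic function of
\[
\left\{\sm{y_1}u{\bar u}{y_2}:\ y_1\in\Z_\Sigma,\ u\in1+M\cO_{K,\Sigma},\ y_2\in M'\Z_\Sigma\right\},
\]
with $M$ large and $D_KM^2\mid M'$. Let $\lambda=\lambda_0\circ w$, where $w$ is the Weyl element of $\SL_2(\Q_\Sigma)$. Up to signs, the displayed matrix corresponds to $\sm1{y_1}01m(u)w\sm1{y_2}01\in G_1$. So the integral at $\Sigma$ runs over an open product of pro-$\ell$ groups that fixes the vector representing $\lambda_0$. For the first coefficient, $r$ is therefore a unit.

On the other hand, the computation in (3), now with $\beta=1$, expresses this coefficient as a unit times $\lambda_0(w\theta\cdot wE'')$. Here $\theta$ is the theta series of $K$ whose Schwartz function at $\Sigma$ is the Fourier transform of $\one_{1+M\cO_{K,\Sigma}}$, and $E''$ is the family of $\delta_2$ with big cell section $\one_{M'\Z_\Sigma}$. Up to units, $w\theta=\g$ (for the modulus given by the norms of $1+M\cO_{K,\Sigma}$) and $wE''=E'$. By \eqref{eq:LSigma}, the numbers $c_x$ interpolate to a unit times $\cL^\Sigma$.
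\end{proof}

\section{Main results}

\subsection{Ordinary cusp forms on $\mathrm U(2,2)$}
Fix a neat tame level that is hyperspecial outside $\Sigma$. Let $\bh$ be the algebra generated over the weight algebra by the Hecke operators at $p$ and at the split primes outside $\Sigma p$, acting on ordinary $p$-adic cusp forms on $G_2$. For a representation $r$ of $G_K$ put $r^\perp=r^{c*}\varepsilon^{-3}$. We use the following known facts (\cite{Hi2}, \cite[\S\S6--7]{SU}, \cite{Shin}).

\begin{enumerate}
\item[(a)] The algebra $\bh$ is reduced, finite and torsion-free over the weight algebra. Its classical points of very regular weight are Zariski dense.
\item[(b)] If an ordinary $R$-adic form has all its singular coefficients in an ideal $\mathfrak a$, then the Hecke operators act on its reduction modulo $\mathfrak a$ through $\bh$.
\item[(c)] There is a $4$-dimensional pseudocharacter $G_{K,\Sigma p}\to\bh$. At a very regular classical point it is the trace of $\bigoplus r(\Pi_j)$, where $\Pi_j$ is cuspidal on $\GL_{n_j}/K$ and $r(\Pi_j)^\perp\simeq r(\Pi_j)$.
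\item[(d)] For $v\mid p$, the weights and the Hecke operators at $p$ define characters $\psi_{v,1},\dots,\psi_{v,4}:G_{K_v}\to\bh^\times$. At the points in (c), the restriction to $G_{K_v}$ is upper triangular with this diagonal, and the exponents of $\varepsilon$ decrease along it.
\end{enumerate}

\begin{lem}\label{lem:const}
Let $r$ be the semisimple representation at a geometric generic point of $\bh$.
\begin{enumerate}
\item Every one-dimensional constituent $\chi$ of $r$ satisfies $\chi=\chi^\perp$.
\item For every irreducible constituent $r_0\simeq r_0^\perp$, the pairing that gives this isomorphism is symmetric.
\end{enumerate}
\end{lem}

\begin{proof}
The traces of the constituents lie in a finite extension of a component of $\bh$. By (a), we may specialize at a very regular classical point where the constituents stay irreducible and distinct ones stay distinct. Then (2) is the sign theorem of Bella\"iche--Chenevier \cite{BC2}.

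If $\chi\neq\chi^\perp$, then some $r'=r(\Pi_j)$ equals $\chi\oplus\chi^\perp\oplus\sigma$. All characters that occur are de Rham, hence automorphic. If $n_j\leq3$, then $r'$ is a sum of characters, which contradicts the cuspidality of $\Pi_j$ by \cite{JS}. If $n_j=4$, we argue as Ramakrishnan does in \cite{Ra}, using the identity
\[
\wedge^2r'\oplus\chi^2\oplus(\chi^\perp)^2\oplus\chi\chi^\perp=\det\sigma\oplus r'\chi\oplus r'\chi^\perp .
\]
Since $\wedge^2\Pi_j$ is automorphic \cite{Kim}, this gives an identity of isobaric representations. The left side has at least three constituents on $\GL_1$ and the right side has one. This contradicts \cite{JS}.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem~B]
Take $\Sigma$ as in Theorem~\ref{thm:NV}, and let $P$ be a height one prime of $R$. By Lemma~\ref{lem:sel}(2), we must show that
\begin{equation}\label{eq:goal}
\len_{R_P}X_P^\Sigma\geq\ord_P\cL^\Sigma .
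\end{equation}
We may assume that $\cL^\Sigma\in P$.

\emph{Step 1: separation of characters.} Suppose that $\delta$ is unramified at $p$ modulo $P$. Then $P$ comes from a prime of $R^+$ whose quotient is finite and faithful over $\I$. So $P$ is killed by a point $x$ of weight $3$ at which $\Psi_x$ has finite order and is highly ramified at $\pp$ and $\bar\pp$. The $L$-value in \eqref{eq:interp} then lies on the edge of the critical strip, and is nonzero. This contradicts $\cL^\Sigma\in P$. Together with \eqref{MT}, \eqref{eq:pm} and \eqref{eq:codim}, this shows that for $v\mid p$
\begin{equation}\label{eq:dist}
\{\rho_v^+,1\}\cap\{\delta,\rho_v^-\}=\emptyset\quad\text{modulo }P.
\end{equation}

\emph{Step 2: the congruence.} Extend $R$ as in \S\ref{sec:Eis}, replace $P$ by a prime above it, and let $n=\ord_P(\zeta^\Sigma\cL^\Sigma)$. By Theorem~\ref{thm:NV} and Proposition~\ref{prop:klingen}(3), some $\bE$ has a coefficient outside $P$. By Proposition~\ref{prop:klingen}(1),(2) and (b), its eigenvalues define an $R$-algebra homomorphism $\bh\hat\otimes_\cO R\to R_P/P^n$. Let $S$ be the henselization of the source at the preimage of $P$. It is a reduced Noetherian local ring, flat over $\bh$, with an ideal $I$ such that $S/I=R_P/P^n$.

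Twist the pseudocharacter in (c) by $\eta^{-1}\varepsilon^3$ and conjugate it by $c$. We get $\mathrm T:G=G_{K,\Sigma p}\to S$ with
\[
\mathrm T\equiv1+\delta+\tr\rho\pmod I.
\]
It is invariant under the anti-involution $\sigma^*=\delta(\sigma)(\sigma^c)^{-1}$ of $S[G]$. Modify the $\psi_{v,j}$ in the same way. At a classical point, the eigenvalues of $\bE$ at $p$ correspond to an ordering of the four characters in its local parameter. They are units only if the exponents $1,0,3-k,2-k$ of $\varepsilon$ appear in decreasing order. Therefore
\begin{equation}\label{eq:order}
(\psi_{v,1},\dots,\psi_{v,4})\equiv(\rho_v^+,1,\delta,\rho_v^-)\pmod I.
\end{equation}

By \eqref{eq:dist}, $\mathrm T$ is residually multiplicity free. So by \cite[Thm.~1.4.4, Prop.~1.5.1, Lem.~1.8.2]{BC1}, the algebra $\mathcal R=S[G]/\ker\mathrm T$ is a generalized matrix algebra, with idempotents $e_1,e_2,e_3$ attached to $1,\delta,\rho$ and with $e_1^*=e_2$. Its entry modules $A_{jk}$ are finitely generated fractional ideals in the total fraction ring $\mathcal K$ of $S$, and $A_{jk}A_{kj}\subset I$ for $j\neq k$. Put
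\[
M_\rho=A_{31}/(A_{32}A_{21}+IA_{31}),\qquad M_\delta=A_{21}/(A_{23}A_{31}+IA_{21}).
\]

\emph{Step 3: Selmer classes.} The quotients of $\mathcal Re_1/I\mathcal Re_1$ by $\mathcal Re_2\mathcal Re_1$ and by $\mathcal Re_3\mathcal Re_1$ are extensions
\[
0\to\rho\otimes M_\rho\to V_\rho\to S/I\to0,\qquad 0\to\delta\otimes M_\delta\to V_\delta\to S/I\to0 .
\]
They are generated by $e_1$, so no pushout to a nonzero quotient of $M_\rho$ or $M_\delta$ splits. The cocycles are continuous with values in finitely generated $R$-modules, because finitely many of the maps $\sigma\mapsto\mathrm T(\sigma\sigma')$ embed $\mathcal R$ in a power of $S$.

Fix $v\mid p$ and let $\mathfrak j_j\subset S[G_{K_v}]$ be the kernel of $\psi_{v,j}$. By (a) and (d), the product $\mathfrak j_1\mathfrak j_2\mathfrak j_3\mathfrak j_4$ maps to zero in $\mathcal R$. By \eqref{eq:dist} and \eqref{eq:order}, the ideals $\mathfrak j_1\mathfrak j_2$ and $\mathfrak j_3\mathfrak j_4$ are comaximal. So
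\[
V\mapsto V^+=\mathfrak j_3\mathfrak j_4V=V[\mathfrak j_1\mathfrak j_2]
\]
is an exact functor from $\mathcal R$-modules to $G_{K_v}$-modules. It keeps the characters $\rho_v^+$ and $1$, and kills $\delta$ and $\rho_v^-$. Hence the class of $V_\rho$ comes locally from $\rho_v^+\otimes M_\rho$, and $V_\delta$ splits locally. In particular $X_P^\Sigma$ surjects onto $M_\rho$.

In each field factor of $\mathcal K$, the module $e_2\mathcal Re_1$ is either zero or lies in the endomorphisms of one self-dual constituent. Let $\langle\,,\rangle$ be the symmetric pairing of Lemma~\ref{lem:const}(2). For $a\in e_2\mathcal Re_1$ and $x$ in the line cut out by $e_1$, we have $\langle ax,x\rangle=\langle x,a^*x\rangle=\langle a^*x,x\rangle$. So $a^*=a$. The cocycle $b(\sigma)=e_2\sigma e_1$ of $V_\delta$ therefore satisfies
\[
b(\sigma)=\delta(\sigma)\,b((\sigma^c)^{-1})=-b(\sigma^c).
\]
As $\delta$ is odd, this says that its class descends to $G_\Q$. Hence $Y_P^\Sigma$ surjects onto $M_\delta$.

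\emph{Step 4: a determinant.} We finish with a variant of the Fitting ideal argument of Mazur--Wiles \cite{MW}. Let $x$ and $y$ be column vectors of generators of $A_{31}$ and $A_{21}$. Choose square presentation matrices over $R_P$ for $M_\rho$ and $M_\delta$ on these generators. Their reductions modulo $P^n$ lift to matrices $a$ and $d$ over $S$ such that
\[
ax+by=0,\qquad cx+dy=0,
\]
where $b$ has entries in $A_{32}$ and $c$ has entries in $A_{23}$.

The vector $(x,y)$ is nonzero in every field factor of $\mathcal K$. Otherwise the $(1,1)$-entry would be a one-dimensional constituent there. Its dual is the $(2,2)$-entry, which is different because $\delta\not\equiv1\pmod P$, and this contradicts Lemma~\ref{lem:const}(1). So $\det\sm abcd=0$.

Every term in this determinant has as many factors from $b$ as from $c$. Since $A_{32}A_{23}\subset I$, we get $\det a\cdot\det d\in I$. Thus
\[
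\len X_P^\Sigma+\len Y_P^\Sigma\geq\len M_\rho+\len M_\delta\geq n=\ord_P\cL^\Sigma+\ord_P\zeta^\Sigma.
\]
Subtracting \eqref{eq:MW} gives \eqref{eq:goal}.
\end{proof}

\subsection{Iwasawa--Greenberg main conjectures}

\begin{prop}\label{prop:crit}
Suppose that, on one cyclotomic line $\phi$, the characteristic ideal of $X_\phi$ contains the specialization of $L_p(\f/K,\xi\omega^i)$. Then $X$ is $R$-torsion and $\Char_R(X)=(L_p(\f/K,\xi\omega^i))$.
\end{prop}

\begin{proof}
By \eqref{eq:goal} and the normality of $R$, the element $D$ of Lemma~\ref{lem:sel} is $h\cL^\Sigma$ for some $h\in R$. The specialization $\cL_\phi^\Sigma$ is nonzero, since the Euler product in \eqref{eq:interp} converges absolutely. By the hypothesis and Lemma~\ref{lem:sel}, $D_\phi$ divides $\cL_\phi^\Sigma$. So $h$ specializes to a unit. As $R$ is local, $h$ is a unit. Now apply Lemma~\ref{lem:sel}(2).
\end{proof}

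\begin{proof}[Proof of Theorem~A]
Let $\xi=1$. Fix a cyclotomic line $\phi$, with newform $f$. By Shapiro's lemma, $X_\phi$ is the sum of the dual cyclotomic Selmer groups of $f$ and $f\otimes\epsilon_K$, on the branch given by $\omega^i$. Under \eqref{MT}, the quotient $\langle f,f\rangle/\phi(c_\f)$ is a unit times the product of the canonical periods. So the specialization of $L_p(\f/K,\omega^i)$ is, up to a unit, the product of the cyclotomic $p$-adic $L$-functions of $f$ and $f\otimes\epsilon_K$ (\cite[\S\S3.4, 12]{SU}, \cite[\S2.4]{CW}).

For each of the two forms, Kato \cite[Thm.~17.4]{Kato} proves that the dual Selmer group is torsion, and that its characteristic ideal divides the $p$-adic $L$-function at every height one prime other than $(\varpi)$. At $(\varpi)$, the deduction in \cite[\S17.13]{Kato} requires the inequality
\begin{equation}\label{eq:kato}
\len\rH^2_{\rm Iw}\leq\len\bigl(\rH^1_{\rm Iw}/\langle z\rangle\bigr)
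\end{equation}
after localization, where $z$ is the zeta element. By \cite[Thm.~12.6]{Kato}, in this localization $z$ is a linear combination of the bottom classes of integral Euler systems. Xu \cite[Thm.~A]{Xu2} proves \eqref{eq:kato} at $(\varpi)$ for the nonzero bottom class of any integral Euler system for an odd two-dimensional representation of $G_\Q$, assuming only that the residual representation is absolutely irreducible. Since $\rH^1_{\rm Iw}$ is free of rank one, \eqref{eq:kato} follows for $z$. So Proposition~\ref{prop:crit} applies.
\end{proof}

\begin{proof}[Proof of Theorem~C]
Let $\phi$ and $f$ be as above, and let $g$ be the weight one newform attached to $\xi^{-1}$. Its level is prime to $Np$, and it is residually irreducible and $p$-distinguished. For such a pair, \cite[Thm.~11.6.4]{KLZ} gives the hypothesis of Proposition~\ref{prop:crit}, provided that $G_{\Q(\mu_{p^\infty})}$ acts on $T=T_f\otimes T_g$ as follows: $T/\varpi T$ is irreducible, some element acts as $-1$, and some element $\gamma$ has $T/(\gamma-1)T$ free of rank one. (There is no exceptional zero, as the weights differ.)

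Since $p\geq7$, the image of $G_\Q$ in $\mathrm{Aut}(T_f)$ contains a conjugate of $\SL_2(\Z_p)$ \cite{Ma}. This group is topologically perfect, and the field cut out by $T_g$ and $\mu_{p^\infty}$ is solvable. So the image of $G_{\Q(\mu_{p^\infty})}$ contains $\SL_2(\Z_p)\otimes1$, which gives the first two conditions. An inertia element at a prime dividing $D_K$, not lying in $G_K$, acts as $1\otimes\diag(1,-1)$. Its product with $\sm1101\otimes1$ serves as $\gamma$.
\end{proof}

\end{document}
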